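\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\veps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sh}{sh}

\title{Lifshitz exponents at arbitrary band edges for Schr\"odinger operators with short- and long-range random potentials}
\author{Claude}
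\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The integrated density of states (IDS) of a periodic Schr\"odinger operator on $\R^d$ with a nonnegative alloy-type perturbation is studied at an open band edge. The single-site potential may have compact support or any integrable, possibly anisotropic, power decay. The dimension is arbitrary, and the Floquet eigenvalues may be degenerate and may cross. It is proved that the Lifshitz exponent exists. It is the volume exponent of the largest ellipsoid that fits both in a sublevel set of the band function and in a box determined by the decay of the potential. For compactly supported potentials the exponent is rational, and the result extends the two-dimensional theorem of Klopp and Wolff to all dimensions. For long-range potentials, regimes between the quantum and the classical one are found. The main tool is an uncertainty principle for rational Fourier multipliers, obtained by polynomial partitioning of phase space.
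\end{abstract}

\section{Introduction}

Let $H_0=-\Delta+V_{\rm per}$ be a $\Z^d$-periodic Schr\"odinger operator on $L^2(\R^d)$, and let
\begin{equation}\label{eq:H}
H_\omega=H_0+\sum_{k\in\Z^d}\omega_k\,u(\,\cdot-k).
\end{equation}
Here $u\ge0$ is the \emph{single-site potential}, and the couplings $\omega_k\ge 0$ are independent and identically distributed. With $\mathcal C=[0,1)^d$, the \emph{integrated density of states} (IDS) is
\[
N(E)=\EE\tr\big(\one_{\mathcal C}\one_{(-\infty,E]}(H_\omega)\one_{\mathcal C}\big);
\]
see \cite{PF}. Suppose that $0$ is the lower end of a band of $H_0$ and that the gap below it survives the perturbation. One then expects that
\begin{equation}\label{eq:lif}
\lim_{E\downarrow0}\frac{\log|\log (N(E)-N(0))|}{\log E}=-\kappa
\end{equation}
for some $\kappa>0$, called the \emph{Lifshitz exponent}.

At the bottom of the spectrum the exponent is known. If $u$ decays like $|x|^{-\nu}$ with $\nu>d$, then $\kappa=\max\{d/2,\,d/(\nu-d)\}$ (see \cite{KS,Me}). These two values are called quantum and classical. Kirsch and Warzel \cite{KWa} showed that anisotropic decay mixes them.

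At an internal edge, the minimum of the band function need not be quadratic or isolated, and several bands may meet there. For compactly supported $u$, Klopp \cite{K99} proved that $\kappa=d/2$ exactly when the edge is nondegenerate. In \cite{K02} he obtained internal tails for sufficiently slowly decaying $u$. Klopp and Wolff \cite{KW} established Lifshitz behavior at degenerate edges for $d=2$ by means of Newton diagrams. Their argument is two-dimensional, and Seelmann and T\"aufer \cite{ST}, who prove localization by another route, point out that it has not been extended to $d\ge3$. Nondegeneracy is now known to be generic \cite{TY}, but this does not determine the exponent for a given $V_{\rm per}$.

In this paper, we determine $\kappa$ at every open edge, in every dimension, and for all rates of power decay. Let $\cE(\theta)$ be the lowest nonnegative Floquet eigenvalue of $H_0$. If $u$ decays like $|x|^{-\nu}$, Theorem \ref{thm:main} states that \eqref{eq:lif} holds with $\kappa$ given by
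\[
\sup\big\{|K|\ \big|\ K\subset\{\cE\le E\}\text{ an ellipsoid},\ \operatorname{diam}K\le E^{1/(\nu-d)}\big\}=E^{\kappa+o(1)} .
\]
Compact support corresponds to $\nu=\infty$.

The lower bound on the IDS comes from a wave packet with quasimomenta in $K$. For the upper bound, one must show that no other state of low energy, however irregular, lives on a smaller set. This is the content of the uncertainty principle in Theorem \ref{thm:up}. It belongs to the circle of questions asking when convex sets govern Fourier restriction estimates (see \cite{Ob}, and \cite{IM} for surfaces in $\R^3$). In the spirit of \cite{Fe}, we prove it by repeatedly cutting phase space and changing canonical coordinates. The cuts are the polynomial partitions of Guth and Katz \cite{GK}, iterated at constant degree as in \cite{AMS}. We apply them in symplectic quotients, where a fibre $\{x=\text{const}\}$ has at most half the dimension. The passage to finite volume follows the idea of periodic approximation in \cite{K99,KP}.

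The model and the results are stated in Section \ref{sec:res}. Section \ref{sec:pre} collects tools from semialgebraic geometry. In Section \ref{sec:chirp}, we prove the uncertainty principle for functions with a polynomial phase. Sections \ref{sec:part} and \ref{sec:up} reduce the general case to this one. The asymptotics of the IDS are derived in Section \ref{sec:ids}.

\section{Model and main results}\label{sec:res}

\subsection{Conditions and notation}

Let $\nu_1,\dots,\nu_d\in(1,\infty]$ satisfy $\sum_j1/\nu_j<1$, and put
\[
U(k)=\Big(1+\sum_j|k_j|^{\nu_j}\Big)^{-1},\qquad \alpha_j=\frac{1/\nu_j}{1-\sum_i1/\nu_i},
\]
where $t^\infty=\lim_{\nu\to\infty}t^\nu$. We impose the following conditions.
\begin{description}
\item[(H1)] $V_{\rm per}$ is real, bounded and $\Z^d$-periodic, and $0\in\sigma(H_0)$.
\item[(H2)] There are $C_0>1$ and a bounded periodic function $u_0\ge0$, bounded away from zero on some open set, such that $u_0(x)U(C_0k)\le u(x+k)\le C_0U(k/C_0)$ for $x\in\mathcal C$ and $k\in\Z^d$.
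\item[(H3)] The $\omega_k$ take values in $[0,1]$, and $\EE\omega_0>0$. For each $\veps>0$, we have $\PP(\omega_0\le t)\ge\exp(-t^{-\veps})$ for small $t>0$.
\item[(H4)] For some $\delta_0>0$ and all $t\in[0,1]$, the operator $H_0+t\sum_ku(\,\cdot-k)$ has no spectrum in $[-\delta_0,0)$.
\end{description}
The choice $\nu_1=\dots=\nu_d=\infty$ covers bounded, compactly supported potentials. A dyadic summation shows that, for suitable $C,c>0$ and small $E>0$,
\begin{equation}\label{eq:U}
\sum_{k:\ \max_j|k_j|E^{\alpha_j}\ge C}U(k/C_0)\le CE,\qquad
U(C_0k)\ge cE^{1+\sum_j\alpha_j}\ \text{ if }\max_j|k_j|E^{\alpha_j}<1 .
\end{equation}

Let $H_0(\theta)$ denote $H_0$ on $\mathcal C$ with $\theta$-quasiperiodic boundary conditions. Its lowest nonnegative eigenvalue $\cE(\theta)$ is a $2\pi\Z^d$-periodic Lipschitz function. We set $Q_E=\prod_j[-E^{\alpha_j},E^{\alpha_j}]$ and
\[
v(E)=\sup\{|K|\mid K\text{ is an ellipsoid contained in $\{\cE\le E\}$ and in a translate of }Q_E\}.
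\]

\subsection{Main results}

\begin{theorem}\label{thm:main}
Assume Conditions {\rm(H1)--(H4)}. Then the limit
\[
\kappa=\lim_{E\downarrow0}\frac{\log v(E)}{\log E}
\]
exists and lies in $(0,\infty)$, and \eqref{eq:lif} holds with this $\kappa$. If every $\nu_j$ is rational or infinite, then $\kappa$ is rational.
\end{theorem}

\begin{example}[Isolated minimum]
Suppose that $\cE$ vanishes only on $2\pi\Z^d$ and is comparable to $\sum_j\theta_j^{2m_j}$ near $0$. Then $\kappa=\sum_j\max\{1/(2m_j),\alpha_j\}$. When all $m_j=1$, we recover the exponents known at the bottom of the spectrum.
\end{example}

\begin{example}[Curved set of minima]
Suppose that $\cE$ is comparable to the squared distance to a sphere, and that all $\nu_j$ equal $\nu$. Then
\[
\kappa=\max\Big\{\frac12,\frac1{\nu-d}\Big\}+(d-1)\max\Big\{\frac14,\frac1{\nu-d}\Big\}.
\]
For $d+2<\nu<d+4$, the tail is neither quantum nor classical, although the potential is isotropic.
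\end{example}

Theorem \ref{thm:main} rests on the following deterministic result.

\begin{theorem}[Uncertainty principle]\label{thm:up}
For all integers $d,n\ge1$, there is $\gamma=\gamma(d,n)\in(0,1/4]$ with the following property. Let $R\ge2$. Let $p,q$ be polynomials of degree at most $n$ with coefficients of modulus at most $R$, such that $0\le p\le q$ and $q\ge1$ on $\R^d$. Put $w=p/q$. Suppose that $V\ge1/R$ and that
\begin{equation}\label{eq:V}
|K|\le Vt^{-n}\quad\text{whenever $t>0$ and $K$ is an ellipsoid on which }w\ge t .
\end{equation}
Let $W$ be the Fourier multiplier with symbol $w(\Xi)e^{-|\Xi|^2}$. Then, for every $\veps>0$,
\begin{equation}\label{eq:up}
\|W^{1/2}\varphi\|_2\le C(d,n,\veps)\,R^\veps V^\gamma\|\varphi\|_1^{2\gamma}\|\varphi\|_2^{1-2\gamma}\qquad(\varphi\in L^1\cap L^2).
\end{equation}
\end{theorem}

\begin{remark}
If $\varphi$ is supported in a set $S$, the right-hand side is at most $CR^\veps(V|S|)^\gamma\|\varphi\|_2$. Wave packets show that the threshold $|S|\approx1/V$ is optimal when $w\ge1/2$ on an ellipsoid of volume about $V$ in the unit ball. We make no claim about the best value of $\gamma$.
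\end{remark}

\section{Preliminaries from semialgebraic geometry}\label{sec:pre}

\subsection{Conventions and standard facts}

In Sections \ref{sec:pre}--\ref{sec:up}, we fix $d$, $n$ and $\veps\in(0,1)$, and $R$ is large. A quantity is \emph{bounded} if it is bounded in terms of $d,n,\veps$. The symbols $\lesssim$, $\approx$ and $O(\cdot)$ refer to such constants. A quantity is \emph{moderate} if it is $O(R^C)$ with $C$ bounded, and \emph{negligible} if it is $O_N(R^{-N})$ for all $N$.

All polynomials have bounded degree, and all semialgebraic sets and maps have bounded complexity. These bounds increase along the proofs, but only a bounded number of times. Some exponents must be independent of them, and we say so in each case.

Each of the small parameters $h,r,\delta,\eta,\mu$ lies between two bounded negative powers of $R$. Suppose that a function is holomorphic and moderate on a complex ball. On a ball smaller by a power of such a parameter, it then agrees with a Taylor polynomial of bounded degree up to any prescribed power of $1/R$.

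We use quantifier elimination, semialgebraic choice and triangulation (see \cite{BPR}), together with the following facts.
\begin{description}
\item[(S1)] A bounded semialgebraic set of dimension at most $k$ is covered by $O(h^{-k})$ balls of radius $h$. For each fixed $\beta>0$, it lies within $h$ of the union of $O(h^{-\beta})$ sets $\Phi([-1,1]^k)$, where $\Phi$ is polynomial with bounded coefficients.
\item[(S2)] A semialgebraic map $f$ on a ball of radius $\varrho$ satisfies $|Df|\lesssim\sup|f|/\varrho$ outside an arbitrarily small fixed fraction of the ball.
\item[(S3)] Let $A$ be compact and semialgebraic. If no projection of $A$ onto $j+1$ coordinates contains a ball of radius $\varrho$, then $A$ lies within $O(\varrho)$ of a semialgebraic subset of dimension at most $j$.
\item[(S4)] Let $F\not\equiv0$ be a polynomial. The points of $[-1,1]^k$ within $\delta$ of a complex zero of $F$ lie within $O(\delta)$ of a semialgebraic set of dimension at most $k-1$, and so form a set of measure $O(\delta)$. If $y_0$ is any other point, then $|F|\approx|F(y_0)|$ on the complex ball of radius $\delta/2$ about $y_0$.
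\item[(S5)] A polynomial of degree at most $n$ has modulus at most $t$ times its maximum over a ball on a fraction $O(t^{1/n})$ of that ball.
\end{description}
Fact (S1) is the Yomdin--Gromov parametrization \cite{Gr} followed by subdivision and Taylor approximation, as in \cite{KR}. Fact (S2) holds because each component of $f$ has boundedly many intervals of monotonicity on every line. For (S3), a semialgebraic set of dimension $i>j$ is, up to a subset of smaller dimension, a bounded union of graphs with bounded derivative over open subsets of coordinate $i$-planes. These open sets contain no ball of radius $\varrho$. Hence every point is within $O(\varrho)$ of the frontier of its graph, and we iterate. For (S4), a point where $|F|$ is maximal on a real ball has no complex zero within a fixed fraction of the radius, so (S3) applies. The last assertion of (S4) follows by factoring $F$ on complex lines. Fact (S5) is the Remez inequality of \cite{BG}.

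\subsection{Three lemmas}

The first lemma is a non-stationary phase estimate that needs no upper bound on the phase.

\begin{lemma}\label{lem:nsp}
Let $F,P$ be polynomials on $\C^N$, let $B$ be the real unit ball, and let $M>0$. Suppose that $\operatorname{Re}F\le0$ on $B$, that $\operatorname{Re}F\le-M$ on $\partial B$, and that $|\nabla F(\zeta)|\ge M$ for all complex $|\zeta|\le2$. Then
\[
\Big|\int_BPe^F\Big|\lesssim e^{-M}\sup_{|\zeta|\le2}|P| .
\]
\end{lemma}

\begin{proof}
Let $A=\{|\zeta|\le2,\ \operatorname{Re}F\le-M\}$. Flowing along $-\nabla\operatorname{Re}F$ at unit speed for unit time moves $B$ into $A$ and keeps $\partial B$ in $A$. Thus $\partial B$ is a boundary in $A$. The pair $(A,\partial B)$ has a semialgebraic triangulation of bounded complexity, and there are boundedly many combinatorial types. Hence $\partial B=\partial\Gamma$ for a semialgebraic chain $\Gamma$ in $A$ with bounded complexity and bounded coefficients. By Crofton's formula, $\Gamma$ has bounded volume. The form $Pe^Fd\zeta_1\wedge\dots\wedge d\zeta_N$ is exact, so its integrals over $B$ and $\Gamma$ agree by Stokes' theorem for such chains \cite{He}.
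\end{proof}

Let $\Omega=\sum_jd\xi_j\wedge dx_j$. Given a complex polynomial $S(x,a)$ on $\C^N\times\C^{N'}$, with arbitrary coefficients, we call the set
\[
\Lambda=\big\{(x,\xi)\in\R^{2N}\ \big|\ |x^*-x|\le h,\ |a|\le2,\ |\nabla S(x^*,a)-(\xi,0)|\le h\text{ for some complex }x^*,a\big\}
\]
\emph{$h$-Lagrangian}. Its $O(h)$-neighborhood lies in an $O(h)$-Lagrangian set. Taking $S=Ca\cdot(x-x_0)$ shows that the same is true of any bounded part of the fibre $\{x=x_0\}$.

\begin{lemma}\label{lem:iso}
Let $\Phi$ be a polynomial map of $y=(y',y'')\in\R^{2m}\times\R^{k-2m}$ into $\R^{2N}$ with bounded coefficients. Suppose that $\Phi^*\Omega=\Omega_0+O(\eta)$ on $[-1,1]^k$, where $\Omega_0$ is a two-form in the variables $y'$ whose matrix has an inverse of norm $O(1/\sigma)$. Let $\Lambda$ be $h$-Lagrangian. Then
\[
\{y'\mid\Phi(y)\in\Lambda\text{ for some }y=(y',y'')\in[-1,1]^k\}
\]
lies within $O(((\eta+h)/\sigma)^{1/2})$ of a semialgebraic set of dimension at most $m$.
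\end{lemma}

\begin{proof}
Suppose that a projection of this set onto $m+1$ coordinates contains a ball of radius $\varrho$. For $t$ in the ball, choose semialgebraically a point $y(t)$ above $t$ and witnesses $x^*(t),a(t)$. Write $\Phi(y)=(x,\xi)$ and $\nabla S(x^*,a)=(\xi^*,b)$. Since $ddS=0$, we have $d\xi^*\wedge dx^*+db\wedge da=0$.

By (S2), there is a point $t$ where the derivatives of $y$ and $a$ are $O(1/\varrho)$, and those of $x^*-x$, $\xi^*-\xi$ and $b$ are $O(h/\varrho)$. At this point the pullback of $\Omega$ is $O(h/\varrho^2)$, so the pullback of $\Omega_0$ is $O((\eta+h)/\varrho^2)$. On the other hand, $Dy'(t)$ does not decrease lengths, and its range $L$ has dimension $m+1$. The subspaces $L$ and $\Omega_0^{-1}L$ of $\R^{2m}$ intersect nontrivially, so $\Omega_0|_L$ has norm $\gtrsim\sigma$. Thus $\varrho^2\lesssim(\eta+h)/\sigma$, and (S3) applies.
\end{proof}

\begin{lemma}\label{lem:pp}
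Fix $m\ge1$, $\beta>0$, $C>0$ and a complexity bound. Any set of $O(r^{-2m})$ weighted points in $\R^{2m}$, of total weight $M$, can be divided into groups of weights $M_i$ with the following properties. Each group lies within $O(r)$ of an algebraic hypersurface. For every semialgebraic set $F$ of dimension at most $m$ and of the given complexity, the groups that come within $Cr$ of $F$ satisfy $\sum M_i^{1/2}\lesssim r^{-\beta}M^{1/2}$.
\end{lemma}

\begin{proof}
For every $D$ there is a nonzero polynomial of degree at most $D$ such that each component of the complement of its zero set has weight at most $C_1D^{-2m}M$ (see \cite{GK}). The set $F$ meets at most $C_2D^m$ of these components (see \cite{BB}). The constants $C_1,C_2$ do not depend on $D$.

Let the points within $2Cr$ of the zero set form one group, and repeat the construction for the remaining points of each component. If $F$ comes within $Cr$ of a remaining point, it meets the component of that point. Hence the groups of generation $j$ contribute at most $(C_1^{1/2}C_2)^jM^{1/2}$. After $O(\log(1/r)/\log D)$ generations, all weights are at most $r^{4m}M$. We make the remaining points singletons, which contribute $O(M^{1/2})$. The claim follows for a large bounded $D$.
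\end{proof}

\section{Functions with polynomial phase}\label{sec:chirp}

From here to the end of Section \ref{sec:up}, we assume the hypotheses of Theorem \ref{thm:up}. The point of the next proposition is that $\gamma$ does not depend on the degrees of $X$ and $\psi$.

\begin{proposition}\label{prop:chirp}
There is $\gamma=\gamma(d,n)\in(0,1/4]$ with the following property. Let $X$ be a polynomial automorphism of $\R^d$ with Jacobian $\pm J$, and let $\psi$ be a real polynomial. Suppose that $X$, $X^{-1}$ and $\psi$ have moderate coefficients. Let $a$ have bounded support and bounded derivatives of every order. Then the function $f$ defined by $f(X(x))=J^{-1/2}e^{i\psi(x)}a(x)$ satisfies
\[
\|W^{1/2}f\|_2\lesssim R^\veps(VJ)^\gamma .
\]
\end{proposition}

We take the Fourier transform in one variable at a time. After $j$ steps, the position and momentum variables are
\[
Y=(\Xi_1,\dots,\Xi_j,X_{j+1},\dots,X_d),\qquad H=(-X_1,\dots,-X_j,\Xi_{j+1},\dots,\Xi_d).
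\]
A \emph{$j$-chirp} is a function $f(Y)$ such that
\[
\int fF\,dY=J^{1/2}\int e^{i\psi(y)}a(y)F(\Phi(y))\,dy
\]
for all test functions $F$. Here $\Phi$ and $\psi$ are real polynomials with moderate coefficients, $|\det D\Phi|\approx J$ on $[-1,1]^d$ with $J^{\pm1}$ moderate, and $a$ is supported in $[-\frac12,\frac12]^d$ and has bounded derivatives. By B\'ezout's theorem, $\Phi$ has bounded multiplicity on the cube. Thus the map $a\mapsto f$ is bounded on $L^2$.

The chirp comes with the local symplectic coordinates
\[
Y=\Phi(y),\qquad H=D\Phi(y)^{-T}(\nabla\psi(y)+\vartheta).
\]
In these coordinates, $p(\Xi)$ and $q(\Xi)$ are polynomials of degree at most $n$ in $\vartheta$. We call the chirp \emph{$B$-sparse} if
\[
\sup_{|\vartheta|\le1}q\gtrsim B\sup_{|\vartheta|\le1}p
\]
for all $y\in[-1,1]^d$ outside a set of measure $O(1/B)$. For $\varrho\ge1$, the supremum of $p$ over $|\vartheta|\le\varrho$ is at most $O(\varrho^n)$ times its supremum over the unit ball. Hence (S5), applied to $q$, shows that a $B$-sparse chirp satisfies
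\begin{equation}\label{eq:sparse}
\big|\{(y,\vartheta)\mid y\in[-1,1]^d,\ |\vartheta|\le\varrho,\ w\ge B^{-1/2}\}\big|\lesssim\varrho^{d+1}B^{-1/(2n)} .
\end{equation}

\begin{lemma}\label{lem:step}
There is $C=C(d)$ with the following property. The Fourier transform of a $B$-sparse $j$-chirp in the variable $Y_{j+1}$ is a sum of $O(\delta^{-C})$ $(j+1)$-chirps, each $\delta^CB^{1/(2n)}$-sparse, and of a function of $L^2$ norm $O(\delta^{1/2})$.
\end{lemma}

\begin{proof}
Write $Y=(Y',t)$ with $t=Y_{j+1}$. In the variable $y$, the vector field $\partial_t$ is rational. Apply (S4) to $\det D\Phi$, to the cofactors of $D\Phi$ and to the numerator of $\partial_t^2\psi$, omitting those that vanish identically. Decompose $a$ by a partition of unity at scale $\delta^2$, and discard the pieces whose centers are within $\delta$ of a complex zero. This costs $O(\delta^{1/2})$ in $L^2$.

Consider a remaining piece. On a complex ball of radius $\delta/2$, each component of $\partial_t$ has essentially constant modulus, and so does $\partial_t^2\psi$. Take flow-box coordinates $(y',s)$ for a multiple of $\partial_t$ of unit size, starting from the coordinate hyperplane transverse to its largest component. They are holomorphic and bi-Lipschitz on a ball of radius $\approx\delta$. Rescale them by $\delta^2$. The amplitude then has bounded support and bounded derivatives, and
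\[
\Phi=(\Phi'(y'),\,t_0(y')+ls),
\]
where $\Phi',t_0$ are polynomials and $l$ is a constant. Replace $\psi$ by a Taylor polynomial. The difference is absorbed in $a$ and shifts $\vartheta$ by $O(1)$. We obtain
\[
\psi=\psi_0(y')+s\psi_1(y')+T\psi_2(y',s),\qquad \psi_2=\tfrac12s^2(1+O(\delta^{1/2}))\quad\text{for complex }|(y',s)|\le\delta^{-1/2},
\]
where $T$ is a real constant, possibly zero.

Let $\tau$ be dual to $t$, and put $\sigma=l\tau-\psi_1(y')$. Up to normalization, the Fourier transform is represented in the variables $(y',\sigma)$ by
\[
e^{i(\psi_0-\tau t_0)}I(y',\sigma),\qquad I=\int e^{i(T\psi_2-\sigma s)}a\,ds .
\]
Define $\zeta$ by $H\cdot dY=\zeta\cdot dy'+\sigma\,ds+d(\psi_0+s\psi_1)$. Subtracting $d(\tau t)$ gives the one-form of the new representation, which is $\zeta\cdot dy'-s\,d\sigma+d(\psi_0-\tau t_0)$. In the variables $(y',s)$, the old $\vartheta$ equals $(\zeta,\sigma)-T\nabla\psi_2$.

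Suppose that $|T|\le1/\delta$. Then $I$ is negligible for $|\sigma|\ge\delta^{-2}$, and it is smooth at scale $\delta$ in $y'$ and at scale $1$ in $\sigma$. Cutting at these scales gives chirps with phase $\psi_0-\tau t_0$. Where their new $\vartheta$ is bounded, we have $\zeta=O(1/\delta)$ and $s=O(1)$, so the old $\vartheta$ is $O(\delta^{-2})$.

Suppose that $|T|>1/\delta$, and put $\sigma=T\tilde\sigma$. Then $I$ is negligible unless $\tilde\sigma$ is bounded. In the latter region, stationary phase gives $I=|T|^{-1/2}e^{iT\psi_*}\tilde a$. Here $\psi_*$ is the value of $\psi_2-\tilde\sigma s$ at its critical point $s_*(y',\tilde\sigma)$, and $\tilde a$ has bounded derivatives. Replacing $T\psi_*$ by a Taylor polynomial gives a chirp. Its new $\vartheta$ is
\[
\big(\zeta-T\partial_{y'}\psi_2(y',s_*),\ -T(s-s_*)\big)+O(1).
\]
Where this is bounded, so are $s$ and the old $\vartheta$.

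In both cases, the region $|\vartheta|\le1$ of a new chirp corresponds, with preservation of measure, to a part of the region $|\vartheta|\lesssim\delta^{-4}$ of the original chirp. By \eqref{eq:sparse}, its subset $\{w\ge B^{-1/2}\}$ has measure $O(\delta^{-C}B^{-1/(2n)})$. Outside a set of base points of comparable measure, this subset fills only a small fixed fraction of the fibre. Such a fibre contains a point where $p\gtrsim\sup p$ and $q\ge B^{1/2}p$. This proves the asserted sparsity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:chirp}]
We may assume that $VJ\le R^{-\veps}$. After a bounded rescaling, $f$ is a $0$-chirp. For fixed $y$, the ball $|\vartheta|\le1$ corresponds to an ellipsoid of volume $\approx1/J$ in the variable $\Xi$. By Markov's inequality for polynomials, $p\ge\frac12\sup p$ on a sub-ellipsoid of comparable volume. Hence \eqref{eq:V} shows that $f$ is $B$-sparse with $B=(VJ)^{-1/n}$.

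Apply Lemma \ref{lem:step} $d$ times, with $\delta_1=B^{-c}$ and $\delta_{j+1}=\delta_j^{C'}$. If $C'=C'(d)$ is large, the sum of all errors is $O(\delta_1^{1/2})$. For a $d$-chirp $f'$, the function $w$ depends only on $y$, so $B'$-sparsity gives $\int w|f'|^2\lesssim1/B'$. If $c=c(d,n)$ is small, the $d$-chirps therefore contribute $O(\delta_1^{1/2})$ as well. Thus $\|W^{1/2}f\|_2\lesssim(VJ)^{c/(2n)}$.
\end{proof}

\section{Partition of phase space}\label{sec:part}

\subsection{Statement}

For $0<\eta\le1$, an \emph{$\eta$-map} is a polynomial map with bounded coefficients of the form
\begin{equation}\label{eq:eta}
\Psi(\tilde x,\tilde\xi)=\big(Y(\tilde x),\ DY(\tilde x)^{-T}(\nabla\phi(\tilde x)+\eta\tilde\xi)\big),
\end{equation}
where $Y$ is a polynomial automorphism of $\R^d$ and $\phi$ is a real polynomial with $\phi(0)=0$. An \emph{$\eta$-box} is the image of a bounded ball under an $\eta$-map.

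Since $\Psi^*\Omega=\eta\Omega$, the inverse of $D\Psi$ is $O(1/\eta)$ on bounded sets. Hence, for bounded $\tilde z$, the polynomial $\Psi^{-1}$ is bounded on a ball of radius $\approx\eta$ about $\Psi(\tilde z)$. Consequently,
\begin{equation}\label{eq:inv}
|D^j\Psi^{-1}(\Psi(\tilde z))|\lesssim\eta^{-j}\qquad(j\ge1).
\end{equation}

Let $\cG$ be the set of points $z=(x,\xi)$ of $\mu\Z^{2d}$ in a bounded ball. For $G\subset\cG$, the \emph{shadow} $\sh G$ is the $C_*\mu$-neighborhood of the projection of $G$ to the $x$-space, where $C_*$ is bounded. Let $\fm$ be a finite measure on $\cG$ and $\ell$ a finite measure on $\R^d$. We put
\[
\cM(G)=\fm(G)^{1/2-\gamma}\,\ell(\sh G)^{2\gamma}.
\]
Let $\Lambda\subset\R^{4d}$ be $O(\mu)$-Lagrangian. Two points $z,z'$ are \emph{linked} if both $(x,x',-\xi,\xi')$ and $(x',x,-\xi',\xi)$ belong to $\Lambda$.

\begin{proposition}\label{prop:part}
There is $\theta_0>0$, depending only on $d$ and $\veps$, with the following property. Let $\cB\ge0$ be a function on the subsets of $\cG$, with $\cB(\emptyset)=0$, such that:
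\begin{description}
\item[(P1)] $\cB(G\cup G')\le\cB(G)+\cB(G')$ for disjoint $G,G'$;
\item[(P2)] $\cB(\bigcup_iG_i)^2\le\sum_i\cB(G_i)^2$ if the $G_i$ are disjoint and there are no links between different $G_i$;
\item[(P3)] $\cB(G)\lesssim\eta^\veps\cM(G)$ if $G$ lies in an $\eta$-box with $\mu\le\eta\le\mu^{\theta_0}$.
\end{description}
Then $\cB(\cG)\lesssim\cM(\cG)$.
\end{proposition}

The constant in (P3) may depend on the degree, the coefficient bound and the radius that define the box. The proof uses a moderate number of pieces. Therefore negligible errors in (P2) and (P3) produce only a negligible error in the conclusion.

\subsection{Proof of Proposition \ref{prop:part}}

We prove the following claim by induction on $k\le2d$.

\emph{There are $\rho_k,\theta_k'>0$, depending only on $d,\veps,k$, with the following property. Let $h\ge\mu$, and suppose that {\rm(P3)} holds for $h\le\eta\le h^{\theta_k'}$. If $G$ lies within $O(h)$ of a semialgebraic set of dimension at most $k$, then}
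\begin{equation}\label{eq:claim}
\cB(G)\lesssim h^{\rho_k}\cM(G).
\end{equation}
The proposition is the case $k=2d$, $h=\mu$. The case $k=-1$ is empty.

Put $\rho=\rho_{k-1}$. We choose $\beta$ small in terms of $d,\veps,\rho$, then $\beta_1$ small in terms of these, and finally $\beta_2$ small in terms of all of them. We set
\[
s=h^{1/(2d+2)},\qquad\delta=h^{\beta_1}.
\]
Every thickness to which the induction hypothesis is applied below, and every $\eta$ used in (P3), is at least $h$ and at most a positive power of $h$ depending only on $d,\veps,k$. This determines $\theta_k'$.

\medskip\noindent\textbf{Step 1: localization.}
By (S1) and (P1), at the cost of a factor $O(h^{-\beta_2})$, we may assume that each $z\in G$ is of the form $\Phi(y(z))+O(h)$ with $y(z)\in[-1,1]^k$. Here $\Phi$ is one polynomial map with bounded coefficients.

Apply (S4) to all minors of the matrices $\Phi^*\Omega$ and $D(x\circ\Phi)$ that do not vanish identically. The points for which $y(z)$ is within $O(\delta)$ of a complex zero contribute $O(\delta^\rho\cM(G))$, by the induction hypothesis. The other parameters are covered by $O(\delta^{-2k})$ cubes of side $\delta^2$. If $y_0$ is the center of such a cube, every minor is comparable in modulus to its value at $y_0$ on the complex ball of radius $\delta/2$.

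It suffices to prove that the points of one cube contribute $O(h^{\rho'}\cM(G))$, with $\rho'>0$ depending only on $d,\veps,\rho,\beta$. The choice of $\beta_1$ and $\beta_2$ then gives \eqref{eq:claim}.

The singular values of the skew matrix $\Phi^*\Omega(y_0)$ occur in pairs. Denote them by $\sigma_1\ge\sigma_2\ge\cdots$, continued by zeros, and put $\sigma_0=1$. Let $m\le d$ be the largest index with $\sigma_m\ge s^m$. Then $\sigma_{m+1}\le s\sigma_m$.

\medskip\noindent\textbf{Step 2: the case $m=0$.}
Here $\Phi^*\Omega=O(s)$ on the complex ball, and we cover the points by $\eta$-boxes. Let $\tau_1\ge\tau_2\ge\cdots$ be the singular values of $D(x\circ\Phi)(y_0)$, continued by zeros, and put $\tau_0=1$. Put $\eta_j=s^{\beta^{d-j}}$ for $0\le j\le d$. Take the largest $j$ with $\tau_j\ge\eta_j^\beta$, and write $\eta=\eta_j$ and $t=\eta^{3\beta}$. Then $\tau_{j+1}\le\eta$ and $s\le\eta\le\eta_0$. We may assume that $\delta\ge\eta^\beta$.

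Choose a $j\times j$ minor of $D(x\circ\Phi)(y_0)$ of maximal modulus. Its rows and columns give splittings $x=(x',x'')$ and $y=(y',y'')$. Subdivide the cube into cubes of side $t^2$. Around the center $(x_1',y_1'')$ of one of them, $(x',y'')$ are holomorphic coordinates on a ball of radius $t$, because $\tau_j\ge\eta^\beta$. By Cramer's rule, in these coordinates,
\[
\partial x''/\partial x'=O(1),\qquad\partial x''/\partial y''=O(\tau_{j+1}).
\]
Thus $x''=g(x')+e$ with $Dg=O(1)$ and $e=O(\eta t)$. Putting $\zeta=\xi'+Dg^T\xi''$, we have
\[
\xi\cdot dx=\zeta\cdot dx'+\xi''\cdot de .
\]
Take the exterior derivative. Cauchy's estimates and $\Phi^*\Omega=O(s)$ give $d(\zeta\cdot dx')=O(\eta/t^2)$. By the Poincar\'e lemma, $\zeta=\nabla\phi(x')+O(\eta/t^2)$ for a holomorphic function $\phi$ with bounded gradient.

Replace $g$ and $\phi$ by Taylor polynomials for $|x'-x_1'|\lesssim t^2$. The formulas
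\[
x'=x_1'+t^2\tilde x',\quad x''=g(x')+\eta\tilde x'',\quad \xi'=\nabla\phi(x')-Dg(x')^T\tilde\xi''+\eta t^{-2}\tilde\xi',\quad\xi''=\tilde\xi''
\]
define an $\eta$-map, since $\eta\le t^2$. The points of $G$ belonging to the small cube have bounded coordinates $(\tilde x,\tilde\xi)$, so they lie in an $\eta$-box. By (P1) and (P3), the total contribution is $O(t^{-4d}\eta^\veps\cM(G))=O(\eta_0^{\veps/2}\cM(G))$.

\medskip\noindent\textbf{Step 3: a symplectic quotient for $m\ge1$.}
Choose a principal $2m\times2m$ minor of $\Phi^*\Omega(y_0)$ of maximal size. It is comparable to $(\sigma_1\cdots\sigma_m)^2$. Split $y-y_0=(y',y'')$ accordingly. By Cramer's rule, the following statements hold on the complex ball. The $y'$-block of $\Phi^*\Omega$ has an inverse of norm $O(1/\sigma_m)$. The $\Phi^*\Omega$-orthogonal complement of the $y'$-directions is a graph $\{dy'=A(y)\,dy''\}$, with $A$ holomorphic and bounded. The restriction of $\Phi^*\Omega$ to this graph is $O(\sigma_{m+1})$.

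Straighten the curves that start on $\{y''=0\}$, lie over rays in $y''$, and are tangent to these graphs. This is a bi-Lipschitz holomorphic change of $y'$ on a ball of radius $\approx\delta$. In the new coordinates, the contraction of $\Phi^*\Omega$ with $y''\cdot\partial_{y''}$ is $O(\sigma_{m+1}|y''|)$. Since $\Phi^*\Omega$ is closed, the homotopy formula for dilations of $y''$ and Cauchy's estimates give
\[
\Phi^*\Omega=\Omega_0+O(\sigma_{m+1}),
\]
where $\Omega_0$ is the restriction of $\Phi^*\Omega$ to $\{y''=0\}$, regarded as a form in $y'$.

Rescale a cube of side $O(\delta^2)$ to $[-1,1]^k$, and replace the parametrization by a Taylor polynomial with $C^1$ error $h$. We keep the notation $\Phi$ and $y(z)$. Lemma \ref{lem:iso} applies with $\eta=\delta^4\sigma_{m+1}+h$ and $\sigma=\delta^4\sigma_m$. For $\beta_1\le1/8$, the resulting distance is $O(r)$, where $r=s^{1/2}$. We apply the lemma to the fibres, and also to $\Lambda$ and the product of two copies of $\Phi$. This gives the following two facts.
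\begin{itemize}
\item[(i)] For each $x$, there is a semialgebraic set $F_x\subset\R^{2m}$ of dimension at most $m$ such that $y'(z)$ is within $O(r)$ of $F_x$ whenever $x\in\sh\{z\}$.
\item[(ii)] There is a bounded semialgebraic set $F\subset\R^{4m}$ of dimension at most $2m$ such that $(y'(z),y'(z'))$ is within $O(r)$ of $F$ whenever $z,z'$ are linked.
\end{itemize}

\medskip\noindent\textbf{Step 4: partition of the quotient.}
Divide the $y'$-space into cubes of side $r$, called \emph{atoms}. Two atoms are linked if they contain $y'(z)$ and $y'(z')$ for some linked $z,z'$. Let $F^+$ be a closed $O(r)$-neighborhood of $F$ that contains the product of any two linked atoms.

Put $\Delta=h^{-\beta}$. Call $y'$ \emph{bad} if some coordinate projection of the slice of $F^+$ over $y'$ contains an interval of length $\Delta r$. The $r$-neighborhood of such a slice has measure $\gtrsim\Delta r^{2m}$, while that of $F^+$ has measure $O(r^{2m})$. Hence the bad set has measure $O(1/\Delta)$. By (S3), it lies within $O(\Delta^{-1/(2d)})$ of a set of dimension at most $2m-1$. By the induction hypothesis, the points $z$ with bad $y'(z)$ contribute $O(\Delta^{-\rho/(2d)}\cM(G))$.

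If $y'$ is not bad, each coordinate projection of its slice is a bounded union of intervals of length at most $\Delta r$. Thus each remaining atom is linked to $O(\Delta^{2d})$ atoms. We can color these atoms with $O(\Delta^{2d})$ colors so that distinct atoms of the same color are not linked.

Fix a color. Apply Lemma \ref{lem:pp} to the centers of its atoms, weighted by $\fm$, and let $G_i$ be the resulting sets of points. Each $G_i$ lies within $O(r)$ of a semialgebraic set of dimension at most $k-1$. Write $\fm_i=\fm(G_i)$ and $\ell_i=\ell(\sh G_i)$. By (i),
\[
\sum_i\fm_i^{1/2}\ell_i=\int\sum_{i:\,x\in\sh G_i}\fm_i^{1/2}\,\ell(dx)\lesssim\Delta\,\fm(G)^{1/2}\ell(\sh G).
\]
Since $4\gamma\le1$, (P2), the induction hypothesis and H\"older's inequality give
\[
\cB\Big(\bigcup_iG_i\Big)^2\lesssim r^{2\rho}\sum_i\fm_i^{1-4\gamma}\big(\fm_i^{1/2}\ell_i\big)^{4\gamma}\lesssim r^{2\rho}\Delta\,\cM(G)^2 .
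\]
Summing over the colors, we obtain $O(\Delta^{2d+1}r^\rho\cM(G))=O(r^{\rho/2}\cM(G))$. This proves \eqref{eq:claim}. \qed

\section{Proof of the uncertainty principle}\label{sec:up}

\subsection{Frames and cutoffs}

Set $\mu=R^{-\veps/(5d)}$. A \emph{frame} is a triple $(X,\psi,\lambda)$, where $X,\psi$ are as in Proposition \ref{prop:chirp} and $\mu^{-4}\le\lambda\le R^3$. In a frame, we identify a function $f$ with $J^{1/2}e^{-i\psi(x)}f(X(x))$. This identification is unitary. We use the operators $Z=(x,-i\lambda^{-1}\nabla_x)$ and the Gaussians
\[
e_z(x)=(\lambda/\pi)^{d/4}e^{i\lambda\xi\cdot x-\lambda|x-x_0|^2/2},\qquad z=(x_0,\xi).
\]

Suppose that $\lambda\ge\mu^{-5}$ and $\mu\le\eta\le\mu^{\theta_0}$. An $\eta$-map \eqref{eq:eta} then defines a \emph{child} frame $(X\circ Y,\ \psi\circ Y+\lambda\phi,\ \eta\lambda)$. The phase space coordinates of the two frames are related by $z=\Psi(\tilde z)$. The number of generations is bounded, because $\theta_0$ depends only on $d$ and $\veps$.

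A function is \emph{carried} by a bounded set $A\subset\R^{2d}$ if it equals $\int_Ac(z)e_z\,dz$ with $c$ moderate, up to an error that is negligible in every Schwartz seminorm. Negligibility does not depend on the frame. Such a function is negligible at distance at least $\mu$ from the $x$-projection of $A$. Its Fourier transform in $x$ is negligible outside a ball of radius $O(\lambda)$.

Let $\{\zeta_z\}_{z\in\mu\Z^{2d}}$ be a nonnegative smooth partition of unity at scale $\mu$. For a bounded set $G\subset\mu\Z^{2d}$, define the \emph{cutoff}
\[
\chi_Gf=\Big(\frac\lambda{2\pi}\Big)^d\int\sum_{z\in G}\zeta_z(z')\,\langle f,e_{z'}\rangle\,e_{z'}\,dz' .
\]
Then $0\le\chi_G\le1$, and $\chi_G$ is additive in $G$. If $\|f\|_2\le1$, then $\chi_Gf$ is carried by the $O(\mu)$-neighborhood of $G$.

\begin{lemma}\label{lem:frame}
The following statements hold in every frame.
\begin{itemize}
\item[\rm(a)] If $G$ lies in the $\eta$-box that defines a child and $\|f\|_2\le1$, then $\chi_Gf$ is carried by a bounded set in the child frame.
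\item[\rm(b)] If $f$ is carried by $A$ and $\chi$ is a cutoff of an ancestor frame, then $\chi f$ is carried by the $\mu$-neighborhood of $A$.
\item[\rm(c)] There is an $O(\mu)$-Lagrangian set $\Lambda$ such that $\langle We_z,e_{z'}\rangle$ is negligible for all bounded $z,z'$ that are not linked.
\end{itemize}
\end{lemma}

\begin{proof}
We use the following moment criterion. If every product of $l$ components of $Z-z$ maps $f$ to a vector of norm $O_l(\mu^{3l/2})$, then $f$ is carried by the $\mu$-ball about $z$. Indeed, since $\lambda^{-1/2}\le\mu^2$, these norms control the moments of $|\langle f,e_{z'}\rangle|^2$ about $z$. We also note that the components of $Z$ in one frame are exactly the Weyl quantizations, in another frame, of the corresponding classical coordinates. This holds because they are operators of order at most one and the Jacobians are constant.

(a) Let $z$ be within $O(\mu)$ of $G$. By \eqref{eq:inv}, the point $\Psi^{-1}(z)$ is bounded, and $\tilde Z-\Psi^{-1}(z)$ is a polynomial in $(Z-z)/\eta$ with bounded coefficients and no constant term. Applied to $e_z$, each factor $(Z-z)/\eta$ contributes $O(\lambda^{-1/2}/\eta)=O(\mu^{3/2})$. The criterion applies.

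(b) Let $Z_0,\lambda_0$ belong to the ancestor. The operator $\chi$ is an integral of the operators $e^{ia\cdot Z_0}$ with a weight that is $O_N((1+\mu|a|)^{-N})$. The region $|a|\ge\mu^{-2}$ is negligible. For other $a$, the operator $e^{ia\cdot Z_0}$ translates the coordinates of the ancestor by $|a|/\lambda_0$. The two frames are related by a $(\lambda/\lambda_0)$-map. By \eqref{eq:inv}, the translation moves bounded points of the present frame by $O(|a|/\lambda)=O(\mu^2)$. Thus conjugation by $e^{ia\cdot Z_0}$ changes $Z$ by a polynomial in $Z$ with coefficients $O(\mu^2)$. The criterion applies to $e^{ia\cdot Z_0}e_z$.

(c) We have $w(\Xi)=\pi^{-1}p(\Xi)\int_{\R^2}e^{-q(\Xi)t\cdot t}dt$. Put $a=R^{-2}(\Xi,t)$ and
\[
\lambda S(x,x',a)=\Xi\cdot(X(x')-X(x))+\psi(x)-\psi(x')+i\big(\Xi\cdot\Xi+q(\Xi)\,t\cdot t\big).
\]
For $z=(x_0,\xi)$ and $z'=(x_0',\xi')$, the number $\langle We_z,e_{z'}\rangle$ is a moderate multiple of $\int pe^F\,dx\,dx'\,da$, where
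\[
F=i\lambda(S+\xi\cdot x-\xi'\cdot x')-\tfrac\lambda2\big((x-x_0)^2+(x'-x_0')^2\big).
\]
Use the variable $\zeta=((x-x_0)/\mu,(x'-x_0')/\mu,a)$, and put $M=\lambda\mu^2/2\ge\mu^{-2}/2$. For real $\zeta$, we have $\operatorname{Re}F\le-M|\zeta|^2$, so the region $|\zeta|\ge1$ is negligible. By Lemma \ref{lem:nsp}, the rest is negligible unless $|\nabla_\zeta F|<M$ at some complex $|\zeta|\le2$. At such a point, $\nabla S=(-\xi,\xi',0)+O(\mu)$. This defines $\Lambda$. Since $W$ is self-adjoint, we may also interchange $z$ and $z'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:up}}

We take $\gamma$ from Proposition \ref{prop:chirp} and normalize $\|\varphi\|_2=1$. Since $\|W^{1/2}\varphi\|_2\lesssim\min\{1,\|\varphi\|_1\}$ and $V\ge1/R$, we may assume that $R$ is large and $\|\varphi\|_1\ge1/R$. Negligible errors can then be absorbed in \eqref{eq:up}, and we omit them.

Because $q\ge1$, the derivatives of $w$ of order $j$ are $O_j(R^j(1+|\Xi|)^{nj})$. The convolution kernel of $W$ is therefore $O_N((1+|\cdot|/R)^{-N})$. Split $\varphi$ into its restrictions $\varphi_Q$ to cubes of side $R^2$. Then $\langle W\varphi,\varphi\rangle\lesssim\sum_Q\langle W\varphi_Q,\varphi_Q\rangle$. By H\"older's inequality, it suffices to treat a function $\varphi$ supported in one cube, say with center $X_0$. The \emph{root} frame is $(X_0+R^2x,\,0,\,R^3)$.

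Consider a chain of frames $0,\dots,l$ starting at the root. Suppose that frame $i+1$ is a child of frame $i$, and that $G_i$ is a set of grid points of frame $i$ in the corresponding box. Put
\[
f=\chi_{G_{l-1}}\cdots\chi_{G_0}\varphi,\qquad D=\bigcap_{i<l}\sh G_i ,
\]
where the shadows are regarded as subsets of the original space. We choose $C_*$ large compared with the number of generations. We claim that, with $\lambda$ belonging to frame $l$,
\begin{equation}\label{eq:node}
\|W^{1/2}f\|_2\lesssim R^{2\veps}V^\gamma\lambda^\veps\,\|f\|_2^{1-2\gamma}\Big(\int_D|\varphi|\Big)^{2\gamma}.
\end{equation}
For $l=0$, this is \eqref{eq:up} with $5\veps$ in place of $\veps$. We argue by induction from the last generation. By Lemma \ref{lem:frame}(a), $f$ is carried by a bounded set in frame $l$ whenever $l\ge1$.

Suppose first that $\lambda<\mu^{-5}$. Then $f$ is the product of a fixed bump function and a trigonometric polynomial with $O(\lambda^d)$ terms. Proposition \ref{prop:chirp} gives
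\[
\|W^{1/2}f\|_2\lesssim\lambda^{d/2}R^\veps(VJ)^\gamma\|f\|_2 .
\]
Let $f^*=\chi_{G_0}\cdots\chi_{G_{l-1}}f$. By Lemma \ref{lem:frame}(b) in frame $i$, the function $f^*$ is negligible outside $\sh G_i$ for each $i<l$. By the same lemma in frame $l$, it is carried by a bounded set. In the original space we therefore have $\|f^*\|_\infty\lesssim\lambda^{d/2}J^{-1/2}\|f\|_2$. Since $\|f\|_2^2=\langle\varphi,f^*\rangle$, it follows that
\[
J^{1/2}\|f\|_2\lesssim\lambda^{d/2}\int_D|\varphi| .
\]
These two estimates and $\lambda^d\le R^\veps$ give \eqref{eq:node}.

Suppose next that $\lambda\ge\mu^{-5}$. Let $\cG$ be the set of grid points of frame $l$ in a sufficiently large bounded ball. Then $W^{1/2}(f-\chi_\cG f)$ is negligible. For $l\ge1$, this holds because $f$ is carried by a bounded set. For $l=0$, it follows from the support of $\varphi$ and the factor $e^{-|\Xi|^2}$, since $\Xi=R\xi$. Define
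\[
\cB(G)=\frac{\|W^{1/2}\chi_Gf\|_2}{R^{2\veps}V^\gamma\lambda^\veps},\qquad\fm(G)=\langle\chi_Gf,f\rangle,\qquad\ell(A)=\int_{D\cap X(A)}|\varphi| .
\]
Property (P1) is the triangle inequality. Property (P2) follows from Lemma \ref{lem:frame}(c), after enlarging $\Lambda$ by $O(\mu)$. Property (P3) is \eqref{eq:node} for a child, because $\|\chi_Gf\|_2^2\le\fm(G)$. Since $\fm(\cG)\le\|f\|_2^2$, Proposition \ref{prop:part} yields \eqref{eq:node}. \qed

\section{Asymptotics of the IDS}\label{sec:ids}

In this section, $\veps>0$ is small and fixed, and $E\downarrow0$. Constants may depend on the model and on $\veps$.

\subsection{Floquet theory and the exponent}

We recall some standard facts (see \cite{Ku}). Near each zero of $\cE$, the spectral subspace of $H_0(\theta)$ for the eigenvalues near $0$ has an orthonormal basis $\psi_1(\theta),\dots,\psi_b(\theta)$ that is real-analytic with values in $H^2(\mathcal C)$. In this basis, $H_0(\theta)$ is a real-analytic matrix $A(\theta)\ge0$ with lowest eigenvalue $\cE(\theta)$. For some $E_0>0$, finitely many such neighborhoods cover $\{\cE\le E_0\}$ modulo $2\pi\Z^d$. By Thomas's theorem, $\{\cE=0\}$ has measure zero. By unique continuation and compactness, if $E_0$ is small, then
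\begin{equation}\label{eq:ucp}
\int_{\mathcal C}u_0|\psi|^2\ge c_0\|\psi\|^2\qquad\text{for all $\theta$ and }\psi\in\operatorname{Ran}\one_{[0,E_0]}(H_0(\theta)),
\end{equation}
with a constant $c_0>0$.

\begin{lemma}\label{lem:kappa}
The limit $\kappa$ in Theorem \ref{thm:main} exists and lies in $(0,\infty)$. It is rational if all $\alpha_j$ are rational.
\end{lemma}

\begin{proof}
If the $\alpha_j$ are rational, then $v$ is globally subanalytic near $0$. It is positive and tends to $0$. Hence $v(E)\sim cE^\kappa$ with $\kappa>0$ rational (see \cite{vdD}). Changing each $\alpha_j$ by at most $\veps$ changes $v(E)$ by a factor at most $E^{-d\veps}$, as one sees by shrinking ellipsoids. The limit therefore exists in general. It is at least its value for $\alpha_1=\dots=\alpha_d=0$.
\end{proof}

We now transfer Theorem \ref{thm:up} to a discrete torus. An \emph{$E$-block} is a cell of the tiling of $\Z^d$ by boxes with sides $\lceil E^{-\alpha_j}\rceil$.

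\begin{lemma}\label{lem:torus}
There is $\gamma>0$, depending on $\veps$, with the following property. Let $L\ge1/E$ be a multiple of the sides of an $E$-block. Let $F$ be a function on $(\Z/L\Z)^d$ with values in a Hilbert space, whose Fourier transform is supported in $\{\cE\le E\}$. Then every union $S$ of $E$-blocks satisfies
\[
\sum_{k\in S}\|F(k)\|^2\lesssim\big(E^{\kappa-(2d+2)\veps}\,\#S\big)^{2\gamma}\sum_k\|F(k)\|^2 .
\]
\end{lemma}

\begin{proof}
We may assume that $F$ is scalar and that $\#S\le E^{-\kappa}$. Extend $F$ to a trigonometric polynomial with frequencies in $[-\pi,\pi]^d$. Multiply it by $\chi(x/L)$, where $\chi$ is a Schwartz function with $|\chi|\ge1$ on $[0,1]^d$ and with spectrum in the unit ball. The product has $L^2$ norm $O(\|F\|)$, and its spectrum lies in $T=\{\theta\in[-4,4]^d\mid\cE(\theta)\le CE\}$. By duality, it suffices to bound $\int_T|\hat\varphi|^2$ for
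\[
\varphi=\sum_{k\in S}c_k\,g(\,\cdot-k),\qquad\sum_k|c_k|^2=1,
\]
where $g$ is a fixed Schwartz function with $\hat g=1$ on $[-4,4]^d$.

Cover $T$ by boxes $\tau$ of a grid with sides $E^{\alpha_j+\veps}$. Let $\hat\varphi_\tau$ be $\hat\varphi$ times a bump function adapted to $\tau$ and equal to $1$ on $\tau$. Then $\sum_\tau\|\varphi_\tau\|_2^2\lesssim1$. Outside $S+\prod_j[-E^{-\alpha_j-2\veps},E^{-\alpha_j-2\veps}]$, the $L^1$ norm of $\varphi_\tau$ is smaller than any power of $E$. Since $S$ is a union of blocks, we get, up to such an error,
\begin{equation}\label{eq:l1}
\|\varphi_\tau\|_1^2\lesssim E^{-2d\veps}\,\#S\,\|\varphi_\tau\|_2^2 .
\end{equation}

Fix $\tau$, with center $\theta^\tau$. Let $\tilde A$ be a Taylor polynomial of $A$ such that $\|A-\tilde A\|\le E$ within distance $E^{\veps/2}$ of $\theta^\tau$. For an integer $m\ge\kappa/\veps$, put
\[
w(\theta)=\frac1b\tr\big(1+E^{-2}\tilde A(\theta)^2\big)^{-1}\cdot\Big(1+\sum_jE^{-2\alpha_j-2\veps}(\theta_j-\theta_j^\tau)^2\Big)^{-m}.
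\]
This is a quotient $p/q$ as in Theorem \ref{thm:up}, with $R$ a power of $1/E$ and with degrees independent of $E$. Moreover, $w\gtrsim1$ on $T\cap\tau$.

Suppose that $w\ge t$ on an ellipsoid $K$. If $t\ge E^\kappa$, then $K\subset\theta^\tau+Q_E$, $K$ lies within $E^{\veps/2}$ of $\theta^\tau$, and $\cE\le2E/t$ on $K$. Hence $|K|\lesssim(E/t)^{\kappa-\veps}$ by Lemma \ref{lem:kappa}. If $t<E^\kappa$, then $|K|\lesssim t^{-d/2}\le E^\kappa t^{-d-1}$. Thus \eqref{eq:V} holds with $V=CE^{\kappa-\veps}$ and $n$ large.

Apply Theorem \ref{thm:up} to $\varphi_\tau$, with its exponent of $R$ so small that the loss is at most $E^{-\veps\gamma}$. The lemma follows from \eqref{eq:l1} by summing over $\tau$.
\end{proof}

\subsection{Periodic approximation}

Let $H_{\omega,L}$ be the operator on $\R^d/L\Z^d$ obtained by repeating periodically the couplings in the cube of side $L$ centered at $0$. Let $H_{0,L}$ be the corresponding unperturbed operator. By (H4) and the min-max principle, $H_{\omega,L}$ has as many negative eigenvalues as $H_{0,L}$, and none of them lies in $[-\delta_0,0)$. Letting $L\to\infty$, we see that $H_\omega$ has no spectrum in $(-\delta_0,0)$. We write $N_0(E)=N(E)-N(0-)$.

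\begin{lemma}\label{lem:per}
If $L\ge E^{-1-\sum_j\alpha_j}$, then
\[
N_0(E)\lesssim\PP\big(\sigma(H_{\omega,L})\cap[0,4E]\ne\emptyset\big)+L^de^{-cEL}.
\]
\end{lemma}

\begin{proof}
Let $\Pi=\one_{[0,E]}(H_\omega)$, so that $N_0(E)=\EE\|\one_{\mathcal C}\Pi\|_{HS}^2$. For any union $\Gamma$ of unit cells, $\|\one_\Gamma\Pi\|_{HS}^2\lesssim|\Gamma|$.

Suppose that $H_{\omega,L}$ has no spectrum in $[0,4E]$. By \eqref{eq:U}, the potentials of $H_\omega$ and $H_{\omega,L}$ differ by at most $E$ on the central half of the cube. Choose about $cEL$ nested cutoff functions $\chi_i$ supported there. We require that $\chi_0=1$ on $\mathcal C$, that $\chi_{i+1}=1$ within distance $1$ of the support of $\chi_i$, and that the derivatives are at most a small multiple of $E$. Then
\[
4E\|\chi_i\Pi\|_{HS}\le\|H_{\omega,L}\chi_i\Pi\|_{HS}\le2E\|\chi_i\Pi\|_{HS}+\|[\Delta,\chi_i]\Pi\|_{HS}.
\]
By Caccioppoli's inequality, the last term is at most $E\|\chi_{i+1}\Pi\|_{HS}$. Hence $\|\chi_i\Pi\|_{HS}\le\frac12\|\chi_{i+1}\Pi\|_{HS}$, and we iterate.
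\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\noindent\textbf{Upper bound.}
Put $E_1=E^{1-\veps}$. Choose a multiple $L$ of the sides of an $E_1$-block with $L\approx E^{-2-\kappa-\sum_j\alpha_j}$. Let $P$ be the spectral projection of $H_{0,L}$ for $[0,E_1]$. For a block $Q$ and $\psi\in\operatorname{Ran}P$, put
\[
a_Q(\psi)=\int_{Q+\mathcal C}u_0|\psi|^2,\qquad a_k(\psi)=\frac{a_Q(\psi)}{\#Q}\quad(k\in Q).
\]

Suppose that $H_{\omega,L}$ has an eigenvalue in $[0,4E]$. By the min-max principle, the nonnegative spectral subspace of $H_{0,L}$ contains a unit vector $\psi'$ with $\langle H_{\omega,L}\psi',\psi'\rangle\le4E$. In particular, $\|\psi'-P\psi'\|^2\le4E^\veps$. By (H2) and \eqref{eq:U}, the random potential on $Q+\mathcal C$ is at least $cE_1u_0\sum_{k\in Q}\omega_k/\#Q$. Therefore the unit vector $\psi=P\psi'/\|P\psi'\|$ satisfies
\begin{equation}\label{eq:small}
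\sum_k\omega_ka_k(\psi)\lesssim E^\veps .
\end{equation}

Put $t=E_1^{\kappa-(2d+3)\veps}$. The set $S=\{k\mid a_k(\psi)>t\}$ is a union of blocks, and $\#S\lesssim1/t$. Apply Lemma \ref{lem:torus} at the energy $E_1$ to the function $F(k)=u_0^{1/2}\psi(\,\cdot+k)\in L^2(\mathcal C)$. It gives $\sum_{k\in S}a_k(\psi)=o(1)$. By \eqref{eq:ucp}, $\sum_ka_k(\psi)\ge c_0$. Together with \eqref{eq:small}, this shows that the random variable
\[
Z=\sup_{\psi\in\operatorname{Ran}P,\ \|\psi\|=1}\ \sum_k(\EE\omega_0-\omega_k)\min\{a_k(\psi),t\}
\]
is at least $c_0\EE\omega_0/2$ on the event under consideration.

We estimate $\EE Z$ in the manner of Rudelson \cite{Ru}. Write $a_k(\psi)=\langle M_k\psi,\psi\rangle$ with $M_k\ge0$ on $\operatorname{Ran}P$, so that $\|\sum_kM_k\|\lesssim1$. Lemma \ref{lem:torus} with all $\alpha_j=0$ and $S$ a single point gives $\|M_k\|\lesssim E^c$ for some $c>0$. Let $\epsilon_k$ be independent random signs. We use symmetrization and the contraction principle \cite[Chapter 11]{BLM}, followed by the matrix Khintchine inequality \cite[Chapter 4]{Tr}. This gives
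\[
\EE Z\lesssim\EE\Big\|\sum_k\epsilon_kM_k\Big\|\lesssim\Big(\Big\|\sum_kM_k^2\Big\|\log L\Big)^{1/2}=o(1).
\]
The function $Z$ is convex in $\omega$, and its Euclidean Lipschitz constant $K$ satisfies $K^2\lesssim t$. For such a function of independent variables in $[0,1]$, Talagrand's inequality states that $\PP(Z\ge\EE Z+s)\le e^{-s^2/(2K^2)}$ (see \cite[Theorem 6.10]{BLM}). Lemma \ref{lem:per} now yields
\begin{equation}\label{eq:upper}
N_0(E)\lesssim\exp\big(-cE^{-(1-\veps)(\kappa-(2d+3)\veps)}\big).
\end{equation}
In particular, $N(0)=N(0-)$.

\medskip\noindent\textbf{Lower bound.}
Take an ellipsoid of volume at least $v(E)/2$ in the definition of $v(E)$, and shrink it about its center by the factor $E^\veps$. Write the result as $K=\theta^0+M(B)$, where $B$ is the unit ball. Let $\tilde A$ be a Taylor polynomial with $\|A-\tilde A\|\le E/2$ on $K$. The lowest eigenvalue of $\tilde A+E$ is then comparable to $E$ on $K$.

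Let $e(\theta)$ be the column of the adjugate of $\tilde A+E$ with the largest supremum on $K$, normalized so that this supremum is $1$. It is a polynomial of degree independent of $E$, and $|Ae|\lesssim E$ on $K$. With a fixed bump function $a$ supported in $B$, put
\[
\varphi=|K|^{-1/2}\int a\big(M^{-1}(\theta-\theta^0)\big)\sum_ie_i(\theta)\psi_i(\theta)\,d\theta ,
\]
where the $\psi_i(\theta)$ are extended quasiperiodically. By Plancherel's theorem, $\|\varphi\|\approx1$ and $\|H_0\varphi\|\lesssim E$. The integrand is smooth at the scale of $K$, so
\[
\sum_k(1+|M^Tk|)^{2j}\|\varphi\|_{H^2(k+\mathcal C)}^2\lesssim_j1\qquad(j\ge0).
\]
We may therefore cut $\varphi$ off smoothly to the set $\Gamma=\{x\mid|M^Tx|\le E^{-\veps}\}$ and normalize it, keeping the bound $\|H_0\varphi\|\lesssim E$.

We have $|\Gamma|\lesssim E^{-2d\veps}/v(E)$, and $\Gamma$ contains a box with sides $\approx E^{-\alpha_j-2\veps}$. Suppose that $\omega_k\le E$ for all $k\in2\Gamma$. By \eqref{eq:U}, the random potential is then $O(E)$ on $\Gamma$, so $\|H_\omega\varphi\|\lesssim E$. Hence $\langle\one_{[0,CE]}(H_\omega)\varphi,\varphi\rangle\ge1/2$. Taking the expectation of the trace over the cells that meet $\Gamma$ and using (H3), we obtain
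\begin{equation}\label{eq:lower}
N_0(CE)\gtrsim|\Gamma|^{-1}\,\PP(\omega_0\le E)^{C|\Gamma|}\ge\exp\big(-E^{-\kappa-(2d+3)\veps}\big).
\end{equation}

Since $\veps$ is arbitrary, \eqref{eq:upper} and \eqref{eq:lower} prove \eqref{eq:lif}. The remaining assertions are contained in Lemma \ref{lem:kappa}. \qed

\end{document}
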